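\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\bC}{\mathbb C}\newcommand{\bZ}{\mathbb Z}\newcommand{\bP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
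\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fp}{\mathfrak p}
\newcommand{\mon}{\mathsf n}\newcommand{\sst}{{\rm ss}}\newcommand{\st}{{\rm s}}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\DR}{DR}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\HL}{HL}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\FL}{FL}
\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\IC}{\mathrm{IC}}

\begin{document}

\title{Beilinson--Bernstein vanishing on the moduli of bundles and Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any simple, simply connected group. We prove that a mixed Hodge module on the stack of (parabolic) $G$-bundles on a curve, and each step of its Hodge filtration, has no higher coherent cohomology after twisting by a dominant line bundle of any level $k\ge0$. The same holds for the associated Lagrangian sheaf on the moduli of semistable Higgs bundles, so the equivariant index of that sheaf is the graded dimension of its space of sections. The main ingredient is a Hodge module with trivial graded de Rham complex, which we construct from the uniformization of the punctured curve.
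\end{abstract}

\maketitle

Let $\Sigma$ be a smooth projective curve of genus $g$ over $\bC$, let $G$ be a simple, simply connected group, and let $\cO(1)$ be the positive generator of the Picard group of the stack $\cM_G$ of $G$-bundles on $\Sigma$. The Verlinde formula has two halves. One computes the index of $\cO(k)$. The other is the vanishing $H^{>0}(\cM_G,\cO(k))=0$ for $k\geq 0$, part of Teleman's Borel--Weil--Bott theorem \cite{Te1}. Both halves were carried over to the stack of Higgs bundles $\cH=T^*\cM_G$ by Halpern-Leistner and Teleman \cite{HL} and by Andersen, Gukov and Pei \cite{AGP}.

On a flag variety, Borel--Weil--Bott vanishing is the first case of a much stronger theorem. By Beilinson and Bernstein \cite{BB}, a dominant line bundle still has no higher cohomology after it is tensored with a $\cD$-module. The $\cD$-modules on $\cM_G$ are the automorphic objects of the geometric Langlands program. The holonomic ones degenerate to Lagrangian sheaves on $\cH$, and equivariant indices of Lagrangian sheaves are a basic tool for testing mirror symmetry \cite{HMP,HH}. So one wants to know whether these indices are dimensions too.

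We show that they are, for every mixed Hodge module and at every level. Let $M$ be a mixed Hodge module on $\cM_G$, regarded as a left $\cD$-module with Hodge filtration $F$, and let $\gr M$ be the associated $\Gm$-equivariant coherent sheaf on $\cH$. Without marked points, our main result (Theorem \ref{thm:main}) says that
\[
H^{i}(\cM_G,F_pM\otimes\cO(k))=0=H^{i}(\cM_G,M\otimes\cO(k))\qquad\text{for all } i>0,\ k\ge 0,\ p\in\bZ .
\]
For $g>1$ it also gives $H^{>0}(\cH^\sst,\gr M\otimes\cO(k))=0$, and hence
\begin{equation}\label{eq:intro}
\sum_p t^p\dim\gr^F_p\,\Gamma(\cM_G,M\otimes\cO(k))=\chi_{\bC^*}(\cH^\sst,\gr M\otimes\cO(k)).
\end{equation}
For $M=\cO$ this is the vanishing behind the classical Verlinde formula. The theorem also applies to every $\cD$-module of geometric origin and to all Hodge ideals of generalized theta divisors. The unstable bundles cannot be discarded: on the moduli \emph{space} of stable bundles the analogous statement can fail at every level (Example \ref{ex:quadrics}).

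The proof has four steps.
\begin{enumerate}
\item We prove that quantization commutes with reduction for $\gr M$, so that its cohomology can be computed on the semistable Higgs bundles. See Corollary \ref{cor:QR}.
\item After adding marked points, we construct a Hodge module $N$ whose graded de Rham complex is built from copies of $\omega^{1/2}$. See Theorem \ref{thm:N}.
\item We filter $\gr M\otimes^L\gr N$ by the graded de Rham complex of a Hodge module on the Higgs moduli itself, and deduce a Kodaira vanishing theorem for this tensor product. See Proposition \ref{prop:tensor}.
\item By (2), $\gr N$ is an iterated extension of shifts of one line bundle. A graded Nakayama argument then removes it from the tensor product.
\end{enumerate}

The closest earlier results are the analogous theorems of Popa and Schnell for abelian varieties \cite{PS} and of Davis and Vilonen for flag varieties \cite{DV2}. In general, Saito's vanishing theorem \cite{Sa2} controls only the graded de Rham complex of $M$. On an abelian variety one gets from there to $\gr M$ because the cotangent bundle is trivial. On a flag variety Davis and Vilonen use the big projective object, whose associated graded is the structure sheaf of the Steinberg variety. The idea of testing against one special Hodge module, as in step (4), comes from these two proofs. Both use a transitive group action, which $\cM_G$ lacks.

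Step (2) is the main new point. The module $N$ is extracted from the Beilinson--Drinfeld eigensheaf \cite{BD} of the Fuchsian uniformization of the punctured curve. The program of Donagi and Pantev predicts that such an eigensheaf degenerates to a line bundle on a Hitchin fiber; see \cite{DP,DPS} for cases in rank two. We prove a substitute for this prediction, at the nilpotent fiber, for all $G$. Our use of Hecke integrals to transfer structure from an eigenvalue to an automorphic sheaf is related to F{\ae}rgeman's \cite{Fae}. Step (1) follows the method of \cite{Te2,HL}. The weight estimate it needs is the window condition that defines the limit categories of P\u adurariu and Toda \cite{PT}; see \cite{MN} for related estimates on unfiltered $\cD$-modules. Step (3) is a Hodge-theoretic form of the functor $\mu hom$ of Kashiwara and Schapira \cite{KS}.

\subsection*{What is proved here?}
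We allow every genus, any number of marked points with arbitrary parahoric structure, and all dominant weights. In particular we cover vector bundles of any rank with fixed determinant of any degree. We prove the vanishing half of the Beilinson--Bernstein theorem and make no claim about generation by global sections. The right side of \eqref{eq:intro} depends only on the equivariant $K$-class of $\gr M$, but we do not evaluate it in closed form for general $M$. Two local lemmas on the $V$-filtration are proved in the appendix.

\section{Background}

Fix $T\subset B\subset G$. Let $\rho$ be the half sum of the positive roots, $\theta$ the highest root, $h^\vee$ the dual Coxeter number, and $K$ the canonical bundle of $\Sigma$. Fix a set $S\subset\Sigma$ of $m$ points and put $\Sigma^\circ=\Sigma\setminus S$. Until \S\ref{sect:main} we assume $2g-2+m>0$.

\subsection{Parabolic bundles}
Let $\cM$ be the stack of $G$-bundles with a reduction to $B$ at each point of $S$, and let $n=\dim\cM$. Its line bundles $\cL(k,\lambda)$ are labeled by a level $k\in\bZ$ and a weight $\lambda_x$ for each $x\in S$ \cite{LS}. We call $\cL(k,\lambda)$ \emph{dominant} if $k\ge0$ and each $\lambda_x$ is dominant with $\langle\lambda_x,\theta^\vee\rangle\le k$. The canonical bundle $\omega$ has the square root $\omega^{1/2}=\cL(-h^\vee,-\rho)$. Given $\cL$, we always write
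\[
\cA=\cL\otimes\omega^{-1/2}.
\]
The letter $\alpha$ denotes a point of $S$ together with a simple affine root. Enlarging the Iwahori subgroup at that point to the corresponding minimal parahoric gives a $\bP^1$-bundle $\pi_\alpha:\cM\to\cM_\alpha$. On its fibers $\omega^{1/2}$ has degree $-1$.

\subsection{Higgs bundles and $\Theta$-strata}\label{sect:higgs}
The stack $\cH=T^*\cM$ classifies strongly parabolic Higgs bundles. The Hitchin map $\cH\to A$ to an affine space of dimension $n$ is flat with fibers of dimension $n$, and $\cH$ has no derived structure \cite{Fal,BD,BKV}. We write quasi-compact open substacks of $\cM$ as $X/H$, with $X$ smooth and quasi-projective and $H$ a general linear group. The preimage of $X/H$ in $\cH$ is $Z/H$, where the zero fiber $Z\subset T^*X$ of the moment map is a complete intersection.

In such a chart, a $\Theta$-stratum \cite{HL2} is a locally closed subvariety $H\times^PZ_\beta\subset Z$. Here $\beta$ is a nontrivial cocharacter of $H$, $P$ is its parabolic, and $Z_\beta$ is the attracting set of an open subset of $Z^\beta$, called the center. Weights on a stratum are $\beta$-weights at points of the center. Our sign convention is that functions on $Z_\beta$ have weights $\le0$. We say that a closed substack is a union of $\Theta$-strata if its complement can be enlarged to the whole stack by adding one closed stratum at a time, through quasi-compact open substacks.

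Let $\cL=\cL(k,\lambda)$ be dominant. The parabolic weights $(\lambda_x+\rho)/(k+h^\vee)$ of $\cA$ lie in the open alcove and define the semistable locus $\cH^\sst$. We use three known facts.
\begin{enumerate}
\item[(H1)] $\cH\setminus\cH^\sst$ is a union of $\Theta$-strata on which $\cA$ has negative weight.
\item[(H2)] $\cH^\sst$ is quasi-compact. It has a good moduli space $\bar\cH$, projective over $A$, to which a power of $\cA$ descends as an ample line bundle.
\item[(H3)] There is a quasi-compact open $\cU\subset\cM$ such that $\cH\setminus T^*\cU$ is a union of $\Theta$-strata which are preimages of substacks of $\cM$ and on which $\cA$ has weight $\le0$. This also holds for $\cL=\omega^{1/2}$.
\end{enumerate}
For (H1) and (H2) see \cite{Fal,Si,HL,FZ}. The parabolic case reduces to equivariant bundles on a Galois cover of $\Sigma$, as in \cite{TW}. For (H3), fix a constant $c$. By \cite[\S9]{DG}, the complement of a large quasi-compact open substack of $\cM_G$ is a union of $\Theta$-strata on which the nilradical of the parabolic reduction has all its Harder--Narasimhan slopes greater than $c$. Refine these strata by the relative position of the flags. When $c$ is large, every Higgs field preserves the reduction, and the level contributes more to the weight of $\cA$ than the flags do.

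We write $\cH^\sst=Z^\sst/H$ in a large enough chart. The map $Z^\sst\to\bar\cH$ is affine.

\begin{lem}\label{lem:stable}
If $S\ne\emptyset$, there is a $\Gm$-stable open substack $\cH^\st\subset\cH^\sst$ which is smooth and Deligne--Mumford, with coarse space projective over $A$. Its complement is a union of $\Theta$-strata on which $\cA$ has weight zero.
\end{lem}

\begin{proof}
Fix $x\in S$. A maximal torus of automorphisms of a point of $\cH$ embeds in $T$ through its action on the flag at $x$, and its image is the connected center of a Levi subgroup containing $T$. Choose a character of $T$ which is nontrivial on each of these finitely many nontrivial subtori. Let $\cH^\st$ be the GIT semistable locus of the corresponding line bundle, relative to $\bar\cH$. A closed orbit in it has a reductive stabilizer on which this line bundle is torsion. So that stabilizer is finite, and hence all stabilizers are finite. The moment map is then a submersion, so $\cH^\st$ is smooth. The complement carries the Kirwan--Ness stratification. The weights of $\cA$ vanish there because a power of $\cA$ descends to $\bar\cH$.
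\end{proof}

\subsection{Hodge modules}\label{sect:hodge}
We use Saito's algebraic mixed Hodge modules \cite{Sa1,Sa2} with complex coefficients, that is, direct summands of complexified real ones (see the appendix of \cite{DV1}). On $X/H$ they are the $H$-equivariant objects on $X$. We shorten ``mixed Hodge module'' to ``Hodge module''. We use left $\cD$-modules, so $F_p$ commutes with smooth pullback. The associated graded $\gr M$ is a coherent sheaf on $\cH$ with support of dimension $n$, and $\gr_pM$ is its part of $\Gm$-weight $p$.

The \emph{graded de Rham complex} of $M$ is the twisted derived restriction of $\gr M$ to the zero section:
\[
\DR(M)=\bigoplus_p\DR_p(M):=\omega\otimes\big(\gr M\otimes^L_{\Sym T_\cM}\cO_\cM\big).
\]
Each $\DR_p(M)$ is a perfect complex in degrees $\le0$. The same definition applies on any smooth stack, and on a Deligne--Mumford stack it gives the usual complex. The functor $\DR$ commutes with external products, and with direct images under representable projective maps \cite[2.3.7]{Sa1}.

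Suppose that $F$ is bounded below. By repeatedly taking the cone of the map from the free module on the lowest weight piece, we obtain an increasing filtration of $\gr M$ in the derived category of $\cH$, with graded pieces
\begin{equation}\label{eq:cells}
\DR_p(M)\otimes\omega^{-1}\otimes\cO_\cH,\qquad\text{generated in weight }p.
\end{equation}

\subsection{Hyperbolic localization}\label{sect:HL}
Let $\Gm$ act on a variety $Y$ through $\beta$, with attracting set $Y^+$. The hyperbolic localization $\HL_\beta$ \cite{Br} is the $!$-restriction to $Y^+$ followed by the $*$-restriction to $Y^\beta$. On equivariant complexes the second step agrees with the direct image along $Y^+\to Y^\beta$. On such complexes $\HL_\beta$ commutes with external products, with pullback to an equivariant vector bundle (up to shift), and with nearby and vanishing cycles of invariant functions \cite{Ri2,De}.

\subsection{The eigensheaf of the uniformizing oper}\label{sect:BD}
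Assume $S\neq\emptyset$ and put $e=h^\vee-1$. The Schubert variety $\Gr^{\le\theta^\vee}$ in the affine Grassmannian has dimension $2e$. Its intersection complex corresponds to the representation $V$ of the dual group with highest weight $\theta^\vee$. It defines a Hecke functor $\bT$ from $\cD$-modules on $\cM$ to complexes of $\cD$-modules on $\cM\times\Sigma^\circ$. The functor $\bT$ also acts on Hodge modules, where we normalize its kernel to be the constant Hodge module on the open orbit.

\begin{thm}[\cite{BD}; with level structure, \cite{Zhu}]\label{thm:BD}
Consider opers for the dual group with regular singularities and zero residue along $S$. The polynomial algebra of functions on the space of such opers acts on $\cD\otimes\omega^{-1/2}$ and quantizes $\bC[A]$. For each such oper $\chi$, the Koszul complex of its maximal ideal resolves a holonomic $\cD$-module $E_\chi$ with full support, and $\bT(E_\chi)\simeq E_\chi\boxtimes V_\chi$.
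\end{thm}

The Fuchsian uniformization of $\Sigma^\circ$ is such an oper for $PGL_2$. Let $\chi$ be its image under the principal homomorphism, and put $E=E_\chi$. Let $\tau$ be the $2e$-th symmetric power of the Fuchsian local system. Then $V_\chi$ is the direct sum of $\tau$ and smaller symmetric powers. The local system $\tau$ is irreducible, and its monodromy at each $x\in S$ is a single unipotent Jordan block. It is a polarized variation of Hodge structure with types $(i,2e-i)$ for $0\le i\le 2e$. In its Deligne extension,
\begin{equation}\label{eq:arakelov}
F^{2e}\simeq K(S)^{e}.
\end{equation}

\section{Quantization commutes with reduction for Hodge modules}

For a representation $U$ of $\Gm$, let $|U|$ be the sum of the absolute values of its weights. Suppose that a nontrivial cocharacter $\beta$ of $H$ fixes $x\in X$. It then acts on the sheaf $\ad$ of infinitesimal automorphisms of the corresponding parabolic bundle. If the summand $\ad_w$ of weight $w\neq0$ has rank $r_w$, then $\chi(\ad_w)+\chi(\ad_{-w})=-r_w(2g-2+m)$. The tangent complex $\fh\to T_xX$ is $R\Gamma(\Sigma,\ad)[1]$, so
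\begin{equation}\label{eq:margin}
|T_xX|-|\fh|=(2g-2+m)\sum_{w>0}w\,r_w>0 .
\end{equation}

\begin{prop}\label{prop:QR}
Let $\cS$ be a closed $\Theta$-stratum in a quasi-compact open substack of $\cH$, and suppose that $\cA$ has weight $\le0$ on it. Then $R\Gamma_\cS(\gr M\otimes\cL)=0$ for every Hodge module $M$.
\end{prop}

\begin{proof}
Write the stratum as $H\times^PZ_\beta$, and regard $\cF=\gr M\otimes\cL$ as a sheaf on the smooth variety $W=T^*X$. Choose an open subset of $W^\beta$, invariant under the centralizer of $\beta$, which meets $Z$ in the center. Let $W_\beta$ be its attracting set. The preimage of $Z$ under $H\times^PW_\beta\to W$ is the stratum. The map is unramified along the stratum, because $\fh/\fp$ injects into the tangent space at each point of the center. So in the formal neighborhood of the stratum, $H\times^PW_\beta$ is a smooth closed subvariety, with some normal bundle $\cN$. Since $\cF$ is supported on $Z$, the complex $R\Gamma_\cS(\cF)$ has an exhaustive filtration whose pieces are shifts of
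\[
R\Gamma\big(W_\beta/P,\ \cF|^L_{W_\beta}\otimes\det\cN\otimes\Sym^j\cN\big),\qquad j\ge0 .
\]
Functions on $W_\beta$, the dual of the nilradical of $\fp$, and $\cN$ all have weights $\le0$. It therefore suffices to show that the derived fiber of $\cF\otimes\det\cN$ at a point $z=(x,\xi)$ of the center has negative weights.

The fiber $\cN_z$ is the quotient of the negative part of $T_xX\oplus T_x^*X$ by $\fh/\fp$. So $\det\cN_z$ has weight $-|T_xX|+\frac12|\fh|$. By Lemma \ref{lem:window}, the derived fiber of $\cF=\gr M\otimes\omega^{1/2}\otimes\cA$ has weights at most $\frac12|T_xX|+\wt\cA$. The sum is at most $-\frac12(|T_xX|-|\fh|)$, which is negative by \eqref{eq:margin}.
\end{proof}

\begin{cor}\label{cor:QR}
Let $M$ be a Hodge module on $\cM$.
\begin{enumerate}
\item If $\cL$ is dominant, then $\bigoplus_pR\Gamma(\cM,\gr_pM\otimes\cL)\simeq R\Gamma(\cH^\sst,\gr M\otimes\cL)$. If $S\ne\emptyset$, this is also $R\Gamma(\cH^\st,\gr M\otimes\cL)$.
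\item If $\cL$ is dominant or $\cL=\omega^{1/2}$, then restriction to $\cU$ does not change the cohomology of $\gr_pM\otimes\cL$, of $F_pM\otimes\cL$, or of $M\otimes\cL$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:QR} to the strata of (H1), of Lemma \ref{lem:stable}, and of (H3). In (2) each stratum comes from a closed substack of a quasi-compact open substack of $\cM$. There $F$ is bounded below and local cohomology commutes with filtered colimits. So the vanishing passes from $\gr_pM$ to $F_pM$ and to $M$.
\end{proof}

\section{A Hodge module with trivial de Rham complex}

In this section $m\ge3$, so that a general parabolic bundle has finite automorphism group.

\begin{thm}\label{thm:N}
There is a simple Hodge module $N$ on $\cM$ such that every cohomology sheaf of
\[
\cG_p:=\DR_p(N)\otimes\omega^{-1/2}
\]
is a trivial vector bundle, and $\cG_p=0$ for all but finitely many $p$.
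\end{thm}

We first find an $N$ with a weak Hecke eigenproperty for $\tau$. The monodromy of $\tau$ at $S$ will force the cohomology sheaves of $\cG_p$ to be evaluation bundles. The identity \eqref{eq:arakelov} will then force them to be trivial. We never need to know that $N=E$.

\subsection{The monodromy of the central sheaf}
Fix $x\in S$. Iwahori-equivariant complexes on the affine flag variety $\Fl$ act on $\cD$-modules on $\cM$ by convolution at $x$. Let $\delta$ be the unit, and let $j_{w!}$ and $\IC_w$ be the standard and simple objects. Write $\psi$ for nearby cycles at $x$ and $\mon$ for the logarithm of monodromy. Then
\[
\psi\,\bT(M)\simeq\cZ*M,
\]
compatibly with $\mon$, where $\cZ$ is Gaitsgory's central sheaf for $V$ \cite{Ga}. The construction of central sheaves is monoidal, $\mon$ is a derivation of it, and $V$ is self-dual. So $\cZ*(-)$ is adjoint to itself, and $\mon$ is adjoint to $-\mon$.

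\begin{lem}\label{lem:central}
The image of $\mon^{2e}:\cZ\to\cZ$ is a copy of $\delta$, with the trivial Hodge structure. Write $\mon^{2e}=u\circ v$ with $v:\cZ\to\delta$ and $u:\delta\to\cZ$. For every simple affine reflection $s$, the map $u$ factors through the inclusion $\delta\to j_{s!}$.
\end{lem}

\begin{proof}
The weight filtration of $\cZ$ is the monodromy filtration centered at $2e$. By semistable reduction, $\cZ$ has weights in $[0,4e]$ and $W_0\cZ$ has finite support. So the image of $\mon^{2e}$ is $W_0\cZ$, and by equivariance it equals $\delta^{\oplus r}$ for some $r$.

Since $R\pi_{\alpha*}\omega^{1/2}=0$, each $\pi_{\alpha*}$ kills $\cD\otimes\omega^{-1/2}$, and therefore kills $E$. Thus $\IC_w*E=0$ for $w\ne1$, and $(-)*E$ is exact on perverse sheaves. So the image of $\mon^{2e}$ on $\cZ*E$ is $E^{\oplus r}$. On the other hand $\cZ*E=E\otimes V$, with $\mon$ acting on $V$ as a principal nilpotent. Hence $r=1$.

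By the Wakimoto filtration of \cite{AB}, $\cZ$ contains $j_{w!}$, where $w$ is the translation by $-\theta^\vee$. The inclusion is the adjunction map for an open orbit in the support of $\cZ$, so it is a map of Hodge modules. For a reduced word $w=s_1\cdots s_{2e}$, the convolution of the maps $\delta\to j_{s_i!}$ is an inclusion $\delta\to j_{w!}$ \cite[Lemma 3]{AB}. Its image has weight zero, so it is $W_0\cZ$. This inclusion factors through each $j_{s_i!}$. Every simple reflection occurs in the word, because $w$ has infinite order.
\end{proof}

\subsection{Construction of $N$}

\begin{prop}\label{prop:eigen}
There is a simple Hodge module $N$ such that $N\boxtimes\tau$ is a direct summand of $\bT(N)$ as a Hodge module, and $\pi_{\alpha*}N=0$ for all $\alpha$.
\end{prop}

\begin{proof}
For a Hodge module $M$, the complex $R\Hom(E,M)$ is a Koszul complex on $R\Gamma(\cM,M\otimes\omega^{1/2})$. By Corollary \ref{cor:QR}(2) it can be computed on a fixed quasi-compact $\cU$, where $M$ has finite length. Let $i$ be the map from a point to $\cM$ given by a general parabolic bundle. It is affine and quasi-finite, so $i_*\bC$ is a Hodge module, and $R\Hom(E,i_*\bC)\ne0$. Let $b\geq0$ be the least integer such that $\Hom(E,M[b])\ne0$ for some Hodge module $M$. By finite length, this minimum is attained by a simple Hodge module $N$.

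The complex $\bT(N)$ is pure, so $\bT(N)=\bigoplus_jB_j[-j]$ with each $B_j$ semisimple. Fix $x\in S$. On $\psi\,\bT(N)=\cZ*N$ the operator $\mon^{2e}$ factors through $N$, which lies in degree zero. So it vanishes on $\psi B_j$ for $j\ne0$.

By adjunction,
\[
\Hom(E,\cZ*N[b])=\Hom(\cZ*E,N[b])=V^*\otimes\Hom(E,N[b]),
\]
and $\mon^{2e}=u\circ v$ is nonzero on this space. So there is a map $\varphi:E\to N[b]$ with $u_N\circ\varphi\ne0$. Let $\gamma$ be the composite
\[
E\boxtimes\tau\longrightarrow\bT(E)\xrightarrow{\ \bT(\varphi)\ }\bT(N)[b].
\]
Then $\mon^{2e}\circ\psi(\gamma)$ is the composite of $u_N\circ\varphi$ with the restriction of $v_E$ to $E\otimes\psi\tau$. That restriction is the split surjection onto $E\otimes\operatorname{im}\mon^{2e}$. So $\mon^{2e}\circ\psi(\gamma)\neq0$, and $\gamma$ has a nonzero component $E\boxtimes\tau\to B_0[b]$.

Let $\mathrm{pr}_*$ be the right adjoint of $(-)\boxtimes\cO_{\Sigma^\circ}$. We have found a nonzero map $E\to\mathrm{pr}_*(B_0\otimes\tau^\vee)[b]$. The cohomology objects of $\mathrm{pr}_*(B_0\otimes\tau^\vee)$ are Hodge modules in degrees $\ge0$. By the minimality of $b$, the one in degree zero is nonzero. If $N'$ is a simple subobject of it, then $N'\boxtimes\tau$ embeds in $B_0$, and so it is a direct summand of $\bT(N)$.

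Now take nearby cycles at any $x\in S$. Then $N'\otimes\psi\tau$ is a summand of $\cZ*N$. On this summand $\mon^{2e}$ has image $N'\otimes W_0\psi\tau$, which is $N'$ as a Hodge module. Since $\mon^{2e}$ factors through the simple object $N$, we get $N'\simeq N$. We also see that $u_N$ has a nonzero component $N\to N\otimes\psi\tau$, so $u_N$ is a split injection. By Lemma \ref{lem:central}, so is $N\to j_{s!}*N$ for every $s$. Convolution with $j_{s!}$ is an equivalence, so $j_{s!}*N$ is indecomposable and this map is an isomorphism. Its cone is a shift of $\pi_\alpha^*\pi_{\alpha*}N$ for $\alpha=(x,s)$. Hence $\pi_{\alpha*}N=0$.
\end{proof}

\subsection{Inert complexes}
Call a perfect complex $\cG$ on $\cM$ \emph{inert} if $R\pi_{\alpha*}(\cG\otimes\omega^{1/2})=0$ for all $\alpha$. Since $\DR$ commutes with $\pi_{\alpha*}$, the complexes $\cG_p$ attached to the module $N$ of Proposition \ref{prop:eigen} are inert. An \emph{evaluation bundle} is the vector bundle associated with a representation of $G(\cO_\Delta)$, for a finite subscheme $\Delta\subset\Sigma$, by restricting $G$-bundles to $\Delta$.

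\begin{lem}\label{lem:inert}
Every cohomology sheaf $U$ of an inert complex is an evaluation bundle. Its pullback to the affine flag variety at any $x\in S$ is trivial.
\end{lem}

\begin{proof}
An inert complex is pulled back along each $\pi_\alpha$, and hence so is $U$. The uniformization map $\Fl\to\cM$ at $x$ is surjective, so any two points of $\cM$ are joined by a chain of fibers of the maps $\pi_\alpha$. Thus $U$ has constant fiber dimension and is locally free. By induction along the tower of $\bP^1$-bundles, $U$ is trivial on every Bott--Samelson variety. Schubert varieties are normal and $\Fl$ is reduced, so $U$ is trivial on $\Fl$.

In particular $U$ is trivial on the fibers of $\cM\to\cM_G$, so it descends to $\cM_G=G(\Sigma\setminus x)\backslash\Gr$ and is trivial on $\Gr$. It therefore comes from a finite dimensional representation of $G(\Sigma\setminus x)$, which is an integral ind-group \cite{LS}. Every ideal of $\fg\otimes\cO(\Sigma\setminus x)$ has the form $\fg\otimes I$. So the representation factors through some $G(\cO_\Delta)$.
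\end{proof}

\subsection{A logarithmic Hecke correspondence}
Regard $\cM$ as the stack of torsors for the group scheme on $\Sigma$ with Iwahori fibers along $S$. In the Beilinson--Drinfeld Grassmannian of this group scheme over $\Sigma$, take the closure of the family $\Gr^{\le\theta^\vee}$ over $\Sigma^\circ$. Resolve it functorially, so that the preimage of $S$ has normal crossings and nothing changes where the family is smooth over $\Sigma$. The resolution is equivariant for the jet group. Twisting by the universal torsor gives a smooth stack with maps
\[
\cM\xleftarrow{\ f\ }\cY\xrightarrow{\ q\ }\cM\times\Sigma .
\]
Here $f$ is smooth, $q$ is flat and projective, and the reduced preimage $D$ of $S$ has normal crossings relative to $f$. Write $\Omega^i_f(\log D)$ for the relative logarithmic forms. Put
\[
\cK^i=\Omega^i_f(\log D)\otimes f^*\omega^{1/2}\otimes q^*\omega^{-1/2},\qquad R^i=Rq_*\cK^i,\qquad \cK=\cK^{2e+1},
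\]
where $\omega$ always means $\omega_\cM$. Note that $\cK$ is a line bundle.

Let $o\in\cM$ be the trivial bundle with the standard flag at every point of $S$. Its automorphism group contains $T$. For a complex on $\cM$ or on $\cM\times\Sigma$, a subscript $\nu$ denotes the part of $T$-weight $\nu$ in its derived restriction to $o$ or to $o\times\Sigma$.

\begin{lem}\label{lem:weightzero}
$(R^i)_\nu=0$ for all $i$ and all $\nu\ne0$.
\end{lem}

\begin{proof}
We first show that $R^i$ is inert on each $\cM\times y$. Let $\cY_\alpha$ be the analogue of $\cY$ for $\cM_\alpha$, and let $\cY'=\cY_\alpha\times_{f,\cM_\alpha}\cM$. Over $\Sigma^\circ$ the stacks $\cY$ and $\cY'$ agree, compatibly with $f$ and with their maps to $\cM_\alpha\times\Sigma$. Both are twists of equivariant normal crossing compactifications of the same variety, and these are dominated by a third. The derived direct image of logarithmic forms is unchanged by a modification along the boundary. So we can compute the direct image of $\Omega^i_f(\log D)\otimes f^*\omega^{1/2}$ to $\cM_\alpha\times\Sigma$ using $\cY'$. There the forms are pulled back from $\cY_\alpha$, while $f^*\omega^{1/2}$ has degree $-1$ on the fibers of $\cY'\to\cY_\alpha$. The direct image vanishes, as claimed.

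The fiber of $\cY$ over $y$ and the relative forms on it are defined by local data at $y$. The central extensions that act on $f^*\omega^{1/2}$ and $q^*\omega^{-1/2}$ cancel. So the pullback of $R^i|_{\cM\times y}$ to the space of modifications of $o$ at $y$ is equivariant for the loop group at $y$.

For $y\in S$, the cohomology sheaves of this pullback are trivial by Lemma \ref{lem:inert}. Their sections form finite dimensional representations of the loop group, which are necessarily trivial. So the perfect complex $(R^i)_\nu$ on $\Sigma$ vanishes at $S$, and hence near $S$. For $y\in\Sigma^\circ$, a choice of formal coordinate shows that its derived fiber does not depend on $y$. So it vanishes everywhere.
\end{proof}

Let $\lambda$ be a coweight in the Weyl orbit of $\theta^\vee$. Modifying $o$ to the $T$-bundle $\cO(\lambda y)$ defines a $T$-fixed section of the global Schubert variety. This section lies in the open orbit of the jet group, which is smooth over $\Sigma$ \cite{Ri1}. So it lifts to a section $s_\lambda:\Sigma\to\cY$ of $q$ over $o\times\Sigma$.

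\begin{lem}\label{lem:degree}
We have $\deg s_\lambda^*\cK=(e+1)(2g-2+m)$. For $y\in\Sigma^\circ$, evaluation at $s_\lambda(y)$ is an isomorphism from $R\Gamma(q^{-1}(o,y),\cK)$ to the fiber of $\cK$.
\end{lem}

\begin{proof}
Let $q'=(f,y):\cY\to\cM\times\Sigma$. On the open orbit both $q$ and $q'$ are smooth. Computing $\omega_\cY$ by each of them gives
\[
\cK^2\simeq\omega_q\otimes\omega_{q'}\otimes K(S)^2 .
\]
Let $\ad$ and $\ad'$ be the sheaves of infinitesimal automorphisms of $o$ and of its modification. The relative tangent spaces of $q$ and $q'$ are the sections of $\ad/(\ad\cap\ad')$ and $\ad'/(\ad\cap\ad')$.

The summand of $\ad$ for a root $\gamma$ is $\cO(-\epsilon_\gamma S)$, where $\epsilon_\gamma+\epsilon_{-\gamma}=1$. The corresponding summand of $\ad'$ is its twist by $ay$, where $a=\langle\gamma,\lambda\rangle$. Suppose $a>0$, and let $y$ vary. Then $\gamma$ contributes $K^{-j}(-\epsilon_\gamma S)$ to $T_{q'}$ for $1\le j\le a$. The root $-\gamma$ contributes $K^{j}(-\epsilon_{-\gamma}S)$ to $T_q$ for $0\le j<a$. Their total degree is $-a(2g-2+m)$. The positive values of $a$ add up to $2e$, which gives the degree.

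Over $y\in\Sigma^\circ$ the residue pairing makes $T_q$ and $T_{q'}$ dual on the open orbit. That orbit has torsion-free Picard group, so $\cK$ is trivial on it. The fiber $q^{-1}(o,y)$ is a resolution of $\Gr^{\le\theta^\vee}$, and on it $\cK$ is the canonical bundle twisted by a line bundle from $\Gr$. Schubert varieties have rational singularities, so the derived direct image of $\cK$ to $\Gr^{\le\theta^\vee}$ is a reflexive sheaf. It is trivial outside codimension two, so it is $\cO$. Finally $R\Gamma(\Gr^{\le\theta^\vee},\cO)=\bC$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:N}}
Take $N$ from Proposition \ref{prop:eigen}. As $N$ is simple, its Hodge filtration is bounded below. We argue by induction on $p$. Suppose that $\cG_i$ has trivial cohomology sheaves for all $i<p$.

Let $j$ denote the inclusions of the open parts over $\Sigma^\circ$. The graded de Rham complex of $j_*j^*f^*N$ is the logarithmic one. Filter it by the degree of forms along $f$. The part of Hodge degree $p$ then has graded pieces
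\[
f^*\DR_{p-l}(N)\otimes\Omega_f^{2e+1-l}(\log D)[l],\qquad l\ge0 .
\]
Apply $Rq_*$, twist by $\omega^{-1/2}$, and take the part of weight $\nu\ne0$. For $l>0$ the direct image is an iterated extension of shifts of $R^{2e+1-l}$, by the induction hypothesis. It contributes nothing, by Lemma \ref{lem:weightzero}. What remains is
\[
\Phi_\nu:=Rq_*(f^*\cG_p\otimes\cK)_\nu .
\]

By the decomposition theorem, $\bT(N)$ is a direct summand of $q_*f^*N$ over $\Sigma^\circ$. So $N\boxtimes j_*\tau$ is a direct summand of $q_*j_*j^*f^*N$. The lowest piece of $\DR(j_*\tau)$ is $K(S)^{e+1}$, by \eqref{eq:arakelov}. It comes from the Hodge type $(2e,0)$, so it has the same Hodge degree as the top forms, that is, as the terms with $l=0$. Hence $(\cG_p)_\nu\otimes K(S)^{e+1}$ is a direct summand of $\Phi_\nu$.

Evaluation along $s_\lambda$ gives a map $\Phi_\nu\to\big(s_\lambda^*(f^*\cG_p\otimes\cK)\big)_\nu$. By Lemma \ref{lem:inert}, the cohomology sheaves of $\cG_p$ are evaluation bundles, so they pull back to trivial bundles on $q^{-1}(o,y)$ for general $y$. By Lemma \ref{lem:degree}, the map is therefore an isomorphism at a general $y$. Lemmas \ref{lem:weightzero} and \ref{lem:degree} also show that $T$ acts trivially on $s_\lambda^*\cK$. So for each cohomology sheaf $U$ of $\cG_p$ we get a generically injective map of vector bundles of the same rank on $\Sigma$,
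\[
U_\nu\otimes K(S)^{e+1}\longrightarrow(s_\lambda^*f^*U)_\nu\otimes s_\lambda^*\cK .
\]
The two line bundles here have the same degree, by Lemma \ref{lem:degree}. Hence $\deg(s_\lambda^*f^*U)_\nu\ge0$.

The bundle $U$ is filtered by tensor products of representations of $G$ evaluated at finitely many points $y_i$. So $(s_\lambda^*f^*U)_\nu$ is filtered by line bundles $\cO(\sum_i\langle\nu_i,\lambda\rangle y_i)$ with $\sum_i\nu_i=\nu$. Its degree is $\langle\nu,\lambda\rangle\dim U_\nu$. Since $\nu\ne0$, we can choose $\lambda$ with $\langle\nu,\lambda\rangle<0$, and this forces $U_\nu=0$. Thus $T$ acts trivially on the representation that defines $U$. The normal subgroup of $G(\cO_\Delta)$ generated by $T$ is the whole group, so $U$ is trivial. This completes the induction.

Finally, on a nonempty quasi-compact Deligne--Mumford open substack of $\cM$ we have $\DR_p(N)=0$ for $p\gg0$. The cohomology sheaves are locally free, so the same holds on all of $\cM$. \qed

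\section{The vanishing theorem}

\subsection{Kodaira vanishing on the Higgs moduli}
Keep $m\ge3$, and let $\cL$ be dominant. The bundle $\cA$ is only semi-ample on $\cH^\st$, so Saito's theorem does not apply as it stands. His proof \cite[2.33]{Sa2} still works when the hyperbolic localizations vanish.

\begin{lem}\label{lem:kodaira}
Let $\mu$ be an $H$-equivariant Hodge module on $Z^\sst$. Suppose that $\HL_\beta\mu=0$ for every nontrivial cocharacter $\beta$, and that the restriction of $\mu$ to $\cH^\st$ has proper support. Then $H^i(\cH^\st,\DR(\mu)\otimes\cA)=0$ for $i>0$.
\end{lem}

\begin{proof}
We use induction on the dimension of the support in $\cH^\st$. Choose $r\ge2$ such that sections of $\cA^r$ embed $\bar\cH$ in a projective space over $A$. Let $D$ be the preimage of a general hyperplane. It is non-characteristic for $\mu$. So the shifted restriction $\mu_D$ is the nearby cycle module for an invariant local equation of $D$, and by \S\ref{sect:HL} it satisfies the same hypotheses. On $\cH^\st$ there is an exact sequence of complexes
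\[
0\to\DR_{\log D}(\mu)\otimes\cA^{1-r}\to\DR(\mu)\otimes\cA\to\DR(\mu_D)[1]\otimes\cA\to0 .
\]
By induction, it suffices to treat the first term.

Off $D$, the $r$-th root of its equation makes $\cA^{1-r}$ a rank one local system of finite order, with residue $(r-1)/r$. Let $\mu'$ be the tensor product of $\mu$ with this local system. The first term is the graded de Rham complex of the $*$-extension of $\mu'$ across $D$. Push forward to the coarse space, where the support is projective, and apply Saito's strictness theorem. This identifies the $i$-th cohomology of the first term with $\gr^FH^i(\cH^\st\setminus D,\mu')$, in the perverse normalization.

The variety $Z^\sst\setminus D$ is affine, so $H^{>0}(Z^\sst\setminus D,\mu')=0$ by Artin's theorem. Let $Z^\st$ be the preimage of $\cH^\st$. Its complement is a union of strata $H\times^PZ_\beta$, each fibered over $H/P$. The cohomology of the $!$-restriction of $\mu'$ to $Z_\beta$ is the cohomology of $\HL_\beta\mu'$ on the center, which is zero. So removing the strata does not change the cohomology, and $H^{>0}(Z^\st\setminus D,\mu')=0$.

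Finally, $Z^\st\to\cH^\st$ is a principal $H$-bundle. The top cohomology of $H$ is one dimensional and lies in degree $\dim H$, which is exactly the shift between the two perverse normalizations. By the Leray spectral sequence, the top nonzero cohomology of $\mu'$ lies in the same degree on $Z^\st\setminus D$ and on $\cH^\st\setminus D$.
\end{proof}

\begin{prop}\label{prop:tensor}
Let $N$ be as in Theorem \ref{thm:N}. For every Hodge module $M$ on $\cM$,
\[
H^i\big(\cH^\st,\ \gr M\otimes^L\gr N\otimes\omega\otimes\cA\big)=0\qquad\text{for }i>0 .
\]
\end{prop}

\begin{proof}
Let $\mu$ be the Hodge module attached to $M$ and $N$ in Lemma \ref{lem:micro}. By part (2) of that lemma, it suffices to check the hypotheses of Lemma \ref{lem:kodaira} for $\mu$. By part (1), it is enough to show that $\HL_\beta N=0$ for every nontrivial $\beta$, and that $\gr N$ has proper support in $\cH^\st$. Put $Q=\gr N\otimes\omega^{1/2}$. By \eqref{eq:cells} and Theorem \ref{thm:N}, $Q$ is a finite iterated extension of shifts of $\cO_\cH$.

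On $T^*X$ the sheaf $\cO_Z$ has a Koszul resolution by $\bigwedge^\bullet\fh$. So the derived fibers of $Q$ at $\beta$-fixed points have weights at most $\frac12|\fh|$. This is less than $\frac12|T_xX|$ by \eqref{eq:margin}, and Lemma \ref{lem:window}(2) gives $\HL_\beta N=0$.

Let $Y$ be a connected component of a reduced fiber of $\cH^\st\to A$. Since $H^0(Y,\cO)=\bC$, the iterated extensions of $\cO_Y$ form an abelian category. So $Q|^L_Y$ has locally free cohomology sheaves, and the support of $Q$ contains $Y$ as soon as it meets $Y$. This support is $\Gm$-stable and has dimension $n=\dim Y$. It therefore lies over $0\in A$, and is proper.
\end{proof}

\subsection{The main theorem}\label{sect:main}
We now allow any genus and any finite set $S$, possibly empty.

\begin{thm}[Beilinson--Bernstein vanishing]\label{thm:main}
Let $G$ be simple and simply connected, let $\cL$ be a dominant line bundle on $\cM$, and let $M$ be a mixed Hodge module on $\cM$. For all $i>0$ and all $p$,
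\[
H^i(\cM,\gr_pM\otimes\cL)=H^i(\cM,F_pM\otimes\cL)=H^i(\cM,M\otimes\cL)=0 .
\]
If $2g-2+m>0$, then also $H^i(\cH^\sst,\gr M\otimes\cL)=0$.
\end{thm}

\begin{proof}
The last assertion follows from the first by Corollary \ref{cor:QR}(1). Adding a marked point replaces $\cM$ by a $G/B$-bundle over it. Pullback to this bundle preserves Hodge modules, their filtrations, dominance, and coherent cohomology. So we may assume $m\ge3$. By Corollary \ref{cor:QR}(2), the statements for $F_pM$ and $M$ follow from the one for $\gr_pM$. By Corollary \ref{cor:QR}(1), it remains to show that
\[
R:=R\Gamma(\cH^\st,\gr M\otimes\cL)
\]
has no cohomology in positive degrees.

The complex $R$ is bounded, and its cohomology groups are finitely generated graded $\bC[A]$-modules. Assume $R\neq0$. Let $d$ be the largest degree with $H^d(R)\ne0$, and let $w$ be the lowest weight occurring in $H^d(R)$. By \eqref{eq:cells}, the complex
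\[
C:=R\Gamma(\cH^\st,\gr M\otimes^L\gr N\otimes\omega\otimes\cA)
\]
has a finite increasing filtration with pieces $C_p=R\Gamma(\cH^\st,\gr M\otimes\cL\otimes\cG_p)$, where the weights are shifted by $p$. By Theorem \ref{thm:N}, $C_p$ is an iterated extension of the complexes $R\otimes W_p^l[-l]$ for $l\le0$. Here $W_p^l$ is the fiber of the $l$-th cohomology sheaf of $\cG_p$. In particular each $C_p$ lies in degrees $\le d$, and $H^d(C_p)=H^d(R)\otimes W^0_p$.

The lowest piece of the Hodge filtration of $N$ gives a nonzero $W_p^0$. Let $p$ be the largest index with $W^0_p\ne0$. The map $H^d(C_{\le p})\to H^d(C_p)$ is surjective, so $H^d(C_{\le p})$ is nonzero in weight $w+p$. For $p'>p$ we have $H^{d-1}(C_{p'})=H^d(R)\otimes W_{p'}^{-1}$, whose weights are all greater than $w+p$. So the classes of weight $w+p$ survive in $H^d(C)$. Thus $H^d(C)\ne0$, and Proposition \ref{prop:tensor} gives $d\le0$.
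\end{proof}

\begin{rem}
The stack of torsors with any standard parahoric structures along $S$ is the base of a flag bundle with total space $\cM$. So the vanishing holds on it too, for every line bundle whose pullback is dominant. This includes vector bundles with fixed determinant of any degree.
\end{rem}

\begin{ex}\label{ex:quadrics}
For $g=2$, the moduli space of stable rank two bundles with fixed odd determinant is an intersection of two quadrics in $\bP^5$. It contains a line with normal bundle $\cN=\cO(1)\oplus\cO(-1)$. Let $M$ be the direct image of the constant Hodge module on this line. Up to a shift of the index, $\gr_pM=\Sym^p\cN$. So for every $k$, both $\gr_pM\otimes\cO(k)$ and $F_pM\otimes\cO(k)$ have nonzero $H^1$ when $p\gg0$. By Theorem \ref{thm:main}, this cohomology disappears for every extension of $M$ to a Hodge module on the whole stack.
\end{ex}

\subsection{The Verlinde formula for Hodge modules}
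Let $\cL$ be dominant. The next statement is immediate from Theorem \ref{thm:main} and Corollary \ref{cor:QR}.

\begin{cor}
Assume $2g-2+m>0$. For every mixed Hodge module $M$,
\[
\gr^F\Gamma(\cM,M\otimes\cL)\simeq H^0(\cH^\sst,\gr M\otimes\cL).
\]
This is a finitely generated $\bC[A]$-module with Hilbert series $\chi_{\bC^*}(\cH^\sst,\gr M\otimes\cL)$. If the singular support of $M$ is nilpotent, then $\Gamma(\cM,M\otimes\cL)$ has finite dimension $\chi(\cH^\sst,\gr M\otimes\cL)$.
\end{cor}

For $M=\cO$ the index is the classical Verlinde number. For $M=N$ it is $\sum_p\operatorname{rank}(\cG_p)\,t^p$ times the parabolic equivariant Verlinde index of $\cA$, which is computed in \cite{HL,AGP}.

By induction on length, the theorem also gives the exactness statement of Beilinson and Bernstein.

\begin{cor}
Consider the $\cD$-modules of finite length on $\cM$ whose composition factors underlie Hodge modules, for instance those of geometric origin. On this category the functor $M\mapsto\Gamma(\cM,M\otimes\cL)$ is exact, and $H^{>0}(\cM,M\otimes\cL)=0$.
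\end{cor}

Finally, the Hodge ideals \cite{MP} of a reduced divisor $D$ are defined by $F_p\cO(*D)=\cO((p+1)D)\otimes I_p(D)$.

\begin{cor}
For every reduced divisor $D\subset\cM$ and every $p\ge0$,
\[
H^{>0}\big(\cM,\ \cO((p+1)D)\otimes I_p(D)\otimes\cL\big)=0 .
\]
\end{cor}

\appendix

\section{Two lemmas on the $V$-filtration}

Here $X$ is any smooth quasi-projective variety with an action of a general linear group $H$, and all Hodge modules are $H$-equivariant. Twisting by $\omega_X^{1/2}$ means shifting weights by half the weight of $\omega_X$.

\subsection{Weights at fixed points}

\begin{lem}\label{lem:window}
Let $M$ be a Hodge module on $X$ and let $\beta$ be a cocharacter of $H$.
\begin{enumerate}
\item At a fixed point $(x,\xi)\in T^*X$, the derived fiber of $\gr M\otimes\omega_X^{1/2}$ has weights in the interval $[-\frac12|T_xX|,\frac12|T_xX|]$.
\item If the weight $\frac12|T_xX|$ occurs at no fixed point, then $\HL_\beta M=0$.
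\end{enumerate}
\end{lem}

\begin{proof}
Near $x$ choose \'etale coordinates which are eigenvectors for $\beta$. Let $t_1,\dots,t_r$ be those of nonzero weights $w_1,\dots,w_r$, with the positive weights first. The derived restriction of $\gr M$ to the fixed locus $T^*(X^\beta)$ is the Koszul complex of $\gr M$ for the operators $t_i$ and $\partial_i$.

Consider one coordinate $t$. Index its $V$-filtration so that $t\partial-a$ is nilpotent on $\gr_V^aM$. By \cite[3.2.1]{Sa1}, the map $t:F_pV^a\to F_pV^{a+1}$ is bijective for $a>-1$, and $\partial:F_p\gr_V^{a+1}\to F_{p+1}\gr_V^{a}$ is bijective for $a<-1$. Filter the Koszul complex for $(t,\partial)$ by the subcomplexes
\[
C^a=\big[\gr^FV^a\xrightarrow{(t,\partial)}\gr^FV^{a+1}\oplus\gr^FV^{a-1}\xrightarrow{(\partial,-t)}\gr^FV^a\big].
\]
The first property shows that $C^a$ is acyclic for $a>0$. The second shows that $C^a/C^{>a}$ is acyclic for $a<-1$. So the Koszul complex is a finite iterated extension of the complexes $C^a/C^{>a}$ with $a\in[-1,0]$. Their terms are associated gradeds of Hodge modules on $\{t=0\}$, and their differentials come from filtered maps of $\cD$-modules there. We can therefore repeat the argument with the next coordinate.

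We end with pieces indexed by $(a_i)\in[-1,0]^r$. The Lie algebra of $\Gm$ acts on $M$ through $\sum w_it_i\partial_i$. So, counting the weights of the Koszul generators, the piece $(a_i)$ has weight $\sum w_ia_i$. After the twist its weight is $\sum w_i(a_i+\frac12)$. This proves (1).

The weight $\frac12\sum|w_i|$ is attained only when $a_i=0$ for $w_i>0$ and $a_i=-1$ for $w_i<0$. For $a=0$ the piece is quasi-isomorphic to $\gr^F$ of $t:\gr_V^{-1}\to\gr_V^0$, which represents the $!$-restriction to $\{t=0\}$. For $a=-1$ it is $\gr^F$ of $\partial:\gr^0_V\to\gr_V^{-1}$, which represents the $*$-restriction. The attracting set is cut out by the $t_i$ with $w_i>0$. So, up to shift, the part of top weight is $\gr^F$ of a complex of Hodge modules representing $\HL_\beta M$. If all its derived fibers vanish then it is acyclic, and so is $\HL_\beta M$.
\end{proof}

\subsection{A filtration on the tensor product}
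Let $M$ and $N$ be Hodge modules on $X$, and let $V$ be the $V$-filtration of $M\boxtimes N$ along the diagonal. We use the following facts from \cite{CD}.

The specialization $\Sp(M\boxtimes N)$ is a monodromic Hodge module on $TX$. It is defined by nearby cycles on the deformation to the normal cone, and it equals $\bigoplus_a\gr_V^a(M\boxtimes N)$ with the induced Hodge filtration. Its Fourier transform
\[
\mu:=\FL\Sp(M\boxtimes N)
\]
is a Hodge module on $T^*X$. It is obtained by pulling back to $TX\times_XT^*X$ and taking vanishing cycles for the pairing. The Hodge filtration of a monodromic module is the direct sum of its pieces in the generalized eigenspaces of the Euler operator, and $\FL$ changes it only by a shift on each eigenspace. Hence, under the identification $T^*(TX)\simeq T^*(T^*X)$ and up to regrading,
\begin{equation}\label{eq:FL}
\gr\mu\simeq\gr\Sp(M\boxtimes N)\otimes\omega_X .
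\end{equation}
The factor $\omega_X$ is the usual determinant twist in the Fourier transform of left modules.

\begin{lem}\label{lem:micro}
\begin{enumerate}
\item The support of $\mu$ lies in $\operatorname{supp}\gr M\cap\operatorname{supp}\gr N$. If $\HL_\beta N=0$, then $\HL_\beta\mu=0$.
\item Let $Z^\circ\subset Z$ be open, stable under $H$ and under scaling, and with finite stabilizers. Regard $\mu$ as a Hodge module on $\cX=Z^\circ/H$. Then $\gr M\otimes^L_{\cO_\cX}\gr N\otimes\omega_X$ has a finite filtration in the derived category of $\cX$, with associated graded $\DR(\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
The statement about $\HL_\beta$ follows from \S\ref{sect:HL}. Indeed, $\mu$ is built from $M\boxtimes N$ by an external product, nearby cycles, pullback to a vector bundle, and vanishing cycles, all equivariantly.

Put $\cF=\gr M\boxtimes\gr N$. Let $I$ be the ideal of the conormal bundle of the diagonal in $T^*(X\times X)$. After changing the sign on the second factor, which preserves $\gr N$, this is the ideal of the diagonal of $T^*X\times T^*X$. Define a decreasing filtration by
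\[
U^c\cF=\bigoplus_pV^{c-p}\gr^F_p(M\boxtimes N).
\]
The same formula on $\gr^F\cD_{X\times X}$ gives the $I$-adic filtration. To see this, note that a normal coordinate, a tangential derivative and a normal derivative have $(F,V)$-degrees $(0,1)$, $(1,0)$ and $(1,-1)$.

The module $\bigoplus_{p,a}F_pV^a(M\boxtimes N)$ is locally finitely generated over $\bigoplus_{p,a}F_pV^a\cD$. This holds because, for $a$ in a fixed class modulo $\bZ$, it is the Rees module of the good Hodge filtration on one step of the $V$-filtration on the deformation to the normal cone \cite[\S2]{CD}. Reducing modulo the Rees parameter of $F$ shows that $\bigoplus_cU^c\cF$ is finitely generated over $\bigoplus_cI^c$. Moreover $\gr_U\cF=\gr\Sp(M\boxtimes N)$. With \eqref{eq:FL}, this proves the statement about supports.

The sheaf $\cF$ is a module over $\cO_{Z\times Z}$. Its derived restriction from $Z^\circ\times Z^\circ$ to the diagonal is the pullback of $\gr M\otimes^L_{\cO_\cX}\gr N$. The Rees module $\bigoplus_c U^c\cF$ is a graded coherent sheaf on the deformation to the normal cone of this diagonal, where we extract a root of the parameter to allow for fractional $c$. This space is smooth. So the derived restriction of the Rees module to $Z^\circ\times\mathbb A^1$ is a bounded graded coherent complex. Such a complex gives a finite filtration of its general fiber, with its special fiber as associated graded. All of this is $H$-equivariant. After twisting by $\omega_X$, the special fiber is
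\[
\gr\mu\otimes^L_{\cO_{TZ^\circ}}\cO_{Z^\circ}.
\]

It remains to identify this complex. The symplectic form identifies $TZ^\circ$ with the bundle of covectors of $T^*X$ along $Z^\circ$ which annihilate the $H$-orbits. This bundle surjects onto the pullback of $T^*\cX$. Near $Z^\circ$, the module $\mu$ is obtained from its descent to $\cX$ by smooth pullback and a closed embedding, and the normal bundle $\fh^*$ has trivial determinant. So $\gr\mu$ is the pullback along this surjection of the associated graded on $T^*\cX$. Restricting to the zero section gives $\DR(\mu)\otimes\omega_\cX^{-1}$, and $\omega_\cX$ is trivial because $\cX$ is symplectic.
\end{proof}

\end{document}
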